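\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\textsc{opt}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}

\title{\textbf{The $k$-tour cover problem for all values of $k$:\\ almost linear time on the plane, a PTAS in space,\\ and no PTAS in doubling metrics}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{$k$-tour cover problem} (capacitated vehicle routing with unit demands), $n$ points have to be covered by tours of minimum total length, each passing through a given origin and serving at most $k$ points.

For points in $\R^d$ and fixed $d$ and $\eps$, we give a $(1+\eps)$-approximation algorithm with running time $O(n\log n)+n\cdot 2^{O((\log 2k)^{(d-1)/2})}$. For all values of $k$, this is an efficient approximation scheme with running time $n^{1+o(1)}$ on the plane, and a polynomial-time approximation scheme (PTAS) in $\R^3$. The main tool is a martingale argument which shows that the flow of vehicles across the boundary of a quadtree cell has a short approximate description.

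We also prove that, under the Exponential Time Hypothesis, the problem has no PTAS in metrics of bounded doubling dimension. The existence of a PTAS in $\R^d$ for $d\ge4$ is not settled here.
\end{abstract}

\section{Introduction}

An instance of the \emph{$k$-tour cover problem} ($k$-TC) consists of a multiset $P$ of $n$ points of a metric space, called clients, an origin $O$, and a capacity $k\le n$. A solution is a set of tours through $O$, each serving at most $k$ clients, which together serve $P$. Its total length is to be minimized. In Operations Research this is the \emph{capacitated vehicle routing problem}, which goes back to Dantzig and Ramser \cite{DR}. For $k=n$ it is the traveling salesperson problem (TSP).

The TSP has a PTAS in every fixed dimension \cite{Ar}, and even in metrics of bounded doubling dimension \cite{BGK}. Progress on $k$-TC has been slower. On the plane, Haimovich and Rinnooy Kan \cite{HK} found a PTAS for $k=O(\log\log n)$, and Asano et al.\ \cite{AKTT} for $k=O(\log n/\log\log n)$ and for $k=\Omega(n)$. Das and Mathieu \cite{DM} gave a quasi-polynomial scheme (QPTAS) for all $k$. From it Adamaszek, Czumaj and Lingas \cite{ACL} derived a PTAS for $k\le2^{\log^{\delta}n}$, where $\delta=\delta(\eps)$. Sitters \cite{Si} reduced $k$-TC to a problem of covering points by many paths, and reached time $n^{O(\log\log n)}$ on the plane for all $k$. Very recently, Friggstad, Grandoni, Mousavi, Ren and Salavatipour \cite{FGMRS} announced a PTAS for Euclidean $k$-TC. We claim no priority for the existence of a PTAS on the plane. The text of \cite{FGMRS} was not available to us, so we cannot compare running times or methods with it, or say which dimensions it covers.

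Beyond the plane, Jayaprakash and Salavatipour \cite{JS} gave a QPTAS for bounded doubling dimension, which includes $\R^d$, and for bounded treewidth and highway dimension. They asked whether these schemes can be made polynomial. For trees this was achieved by Mathieu and Zhou \cite{MZ}.

Our \textbf{main result} (Theorem~\ref{thm:main}) is a randomized $(1+\eps)$-approximation algorithm for $k$-TC in $\R^d$ that runs in time
\[
O(n\log n)+n\cdot2^{O((\log 2k)^{(d-1)/2})}.
\]
On the plane this is at most $n\cdot2^{O(\sqrt{\log n})}$ for every $k$, so the exponent of $n$ tends to $1$ for every $\eps$. In $\R^3$ we get a PTAS for every $k$. For $d\ge4$ we get a PTAS for $k\le2^{O(\log^{2/(d-1)}n)}$, where the power of the logarithm does not depend on $\eps$.

The obstacle to a fast quadtree algorithm is that many vehicles may cross the boundary of a cell, and their crossings cannot be patched away. Recording the crossings at relative resolution $1/K$ loses a fraction $1/K$ of the optimum at each of $\log n$ levels, which suggests $K\approx\log n$. We instead \emph{predict} the crossings below this resolution from the input. The density of the optimal solution with respect to a light spanner is a bounded martingale, so its changes over $\log n$ levels add up to only $O(\sqrt{\log n})$. Hence $K=O(\sqrt{\log n})$ suffices, and a boundary can be described with $O(K^{d-1})$ bits.

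Our \textbf{second result} (Theorem~\ref{thm:hard}) answers the question of \cite{JS} for doubling metrics in the negative. Under the Exponential Time Hypothesis (ETH), $k$-TC has no PTAS in metrics of a certain constant doubling dimension. Thus $k$-TC and TSP behave differently there. The construction exploits the same square root: it superimposes $h$ independent fluctuations of size $1/\sqrt h$ on one flow of vehicles.

Section~\ref{sec:pre} collects the facts that we use. Section~\ref{sec:red} reduces $k$-TC to a path cover problem, which is approximated in Section~\ref{sec:core}. Section~\ref{sec:scheme} assembles the scheme. Section~\ref{sec:hard} contains the lower bound and can be read independently. We end with final remarks.

\section{Preliminaries}\label{sec:pre}

In Sections~\ref{sec:pre}--\ref{sec:scheme}, $d\ge2$ and a small $\eps>0$ are fixed. Constants in $O(\cdot)$ may depend on both, and those in $O_d(\cdot)$ depend only on $d$. It is enough to reach the ratio $1+O_d(\eps)$. We use the real RAM with rounding, and put $L=\lceil\log_2 n\rceil$. We write $r(p)$ for the distance from $p$ to $O$, $|U|$ for the total length of a set $U$ of walks, and $\opt$ for the optimum.

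\begin{fact}[\cite{HK}]\label{f:hk}
Let $rad=\frac2k\sum_{p\in P}r(p)$, and let $mst$ be the length of a minimum spanning tree of $P\cup\{O\}$. Then $\max(rad,mst)\le\opt\le rad+2\,mst$.
\end{fact}

\begin{fact}[\cite{GLN}]\label{f:span}
For fixed $\beta>0$ and $n$ points in $\R^d$, one can find in time $O(n\log n)$ a graph on them with $O(n)$ edges which preserves distances up to a factor $1+\beta$ and is at most a constant times longer than a minimum spanning tree.
\end{fact}

\begin{fact}[\cite{ACRX}]\label{f:match}
For fixed $\beta>0$, a $(1+\beta)$-approximate minimum-length perfect matching between two sets of $n$ points in $\R^d$ can be found in time $nL^{O(1)}$.
\end{fact}

For a finitely supported signed or vector measure $\sigma$, we denote its total variation by $|\sigma|$. If a signed measure $\sigma$ has total mass zero, then $\|\sigma\|$ is the minimum cost of transporting its negative part to its positive part. This is a norm. For a flow $x$ on a graph with oriented edges $e$ of lengths $\ell_e$, let
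\[
\partial x=\sum_e x_e(\delta_{\mathrm{head}(e)}-\delta_{\mathrm{tail}(e)}),\qquad\text{so that}\qquad\|\partial x\|\le\sum_e\ell_e|x_e|.
\]

\section{Reduction to a path cover problem}\label{sec:red}

Rings were introduced in \cite{ACL}. Their randomized form, the tour types, and the idea of exchanging parts of tours of one type are taken from \cite{Si}. We need a version that runs in nearly linear time and tolerates inexact counts of clients.

\subsection{Rings}

Clients at $O$ are served for free. Group the others by the value of $\lfloor\eps\ln r(p)+u\rfloor$, where $u$ is uniform in $[0,1)$. Let $pq$ be an edge of an optimal solution with $0<r(p)\le r(q)$. Its ends are separated with probability at most $\eps|pq|/r(p)$, and rerouting it through $O$ then costs at most $2r(p)$ extra. So the optima of the groups add up to at most $(1+2\eps)\opt$ in expectation.

We solve each group separately. After scaling, the instance is \emph{bounded}: $O=0$ and $1\le r(p)\le\Delta=e^{1/\eps}$ for all clients. By Facts~\ref{f:hk} and~\ref{f:span} we can compute a number $W$ with $\opt\le W=O(\opt)$.

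\subsection{Types and colors}

An \emph{anchor} is a point of $\eps^2\Z^d$. A \emph{type} $\tau$ is a sequence of anchors $O=a_0,\dots,a_h=O$ with $h\le3\Delta/\eps^2$ and consecutive distances at most $2\eps$. A \emph{color} is a pair $c=(\tau,i)$ with $1\le i\le h$. Its terminals are $a_c=a_{i-1}$ and $b_c=a_i$. Partition space into grid \emph{boxes} of diameter $\eps$. A box is \emph{permitted} for $c$ if it contains a point within distance $2\eps$ of $a_c$. There are $O(1)$ types, colors and nonempty boxes.

Suppose that we are given integers $m_\tau\ge0$. Put $m=\sum_\tau m_\tau$ and $m_{(\tau,i)}=m_\tau$, and discard the types with $m_\tau=0$. A \emph{path cover} gives every client a color for which its box is permitted. For every color $c$ it also has $m_c$ walks from $a_c$ to $b_c$, which together visit the clients of color $c$. Its \emph{profile} is the vector of the numbers $n_{cB}$ of clients of color $c$ in box $B$. The profile of a permitted coloring is \emph{admissible} if the colors of each type $\tau$ have at most $km_\tau$ clients in total.

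\begin{lemma}\label{l:types}
There are numbers $m_\tau$, each zero or of the form $\lfloor(1+\eps^2/\Delta)^i\rfloor$, with $m\le\min(2n,\opt)$, for which some path cover of length $(1+O_d(\eps))\opt$ has an admissible profile.
\end{lemma}

\begin{proof}
Interrupt every optimal tour by a return to $O$ after each stretch of length $\Delta/\eps$, and drop the resulting tours that serve no client. This costs at most $2\eps\,\opt$. Now there are at most $n$ tours, and their lengths lie between $2$ and $2\Delta/\eps$. Cut each tour into legs of length $\eps$, the last possibly shorter, and make a detour to the nearest anchor at each cut. This costs $O_d(\eps)\opt$. It gives each tour a type and each client a permitted color. Finally, round the number of tours of each type up to the stated form by adding empty tours. There are at most $\eps^2\opt/\Delta$ of these, each of length at most $6\Delta/\eps$.
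\end{proof}

\subsection{Restoring the capacities}

\begin{lemma}\label{l:repair}
There is a constant $\gamma>0$ with the following property. Let $U$ be a path cover with profile $(n_{cB})$, and suppose that some admissible profile satisfies $|n'_{cB}-n_{cB}|\le\gamma n_{cB}$ for all $c,B$. Then a $k$-tour cover of length $(1+O(\eps))|U|+O(\eps m)$, with absolute constants, can be found in time $O(n\log n)$.
\end{lemma}

\begin{proof}
Let $t_0=O(1)$ bound the number of triples $(c,c',B)$, and put $\gamma=\eps/t_0^3$. We find a suitable $n'$ by an integral flow computation of constant size.

\emph{Balancing the types.} The profile $n'$ arises from $n$ by moving, for each triple, at most $\gamma\min(n_{cB},n_{c'B})$ clients of $B$ from $c$ to $c'$. Regard each triple for which this minimum is positive as an edge between the types of $c$ and $c'$, weighted by the minimum. Take a maximum-weight spanning forest and reroute every transfer along it. No edge on the forest path is lighter than the edge it replaces, so a forest edge of weight $w$ carries at most $\gamma t_0w$ clients. We obtain the same totals per type as in $n'$ with fewer than $m$ transfers, and each pair $(c,B)$ gives away $t\le\gamma t_0^2n_{cB}$ clients.

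The clients of $(c,B)$ lie on a path of length at most $|U|+\eps m$: follow the walks of $c$ and jump between them inside $B$. If $t\ge1$, some $t$ consecutive clients span at most a fraction $2\gamma t_0^2$ of this path. Split them into consecutive groups, one for each recipient $c'$, and insert each group as a loop at the start of a walk of $c'$. This costs the length of the group plus $6\eps$. The total cost is at most $2\eps(|U|+\eps m)+6\eps m$.

\emph{Balancing the tours of one type.} Shortcut the walks to their clients, and concatenate them into $m_\tau$ tours of type $\tau$. These serve at most $km_\tau$ clients. While some tour $A$ serves more than $k$ clients, another tour $A'$ serves fewer. Cut both within the same leg and exchange their suffixes. If the two cuts are moved from the start to the end, one client at a time, then the load of the tour that begins like $A$ changes in unit steps from that of $A'$ to that of $A$. So some choice makes it exactly $k$. The exchange keeps the type and costs at most $12\eps$. A tour of load $k$ is never changed again, so there are at most $m$ exchanges in total. Each takes time $O(\log n)$ if the legs are kept in balanced search trees.
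\end{proof}

\section{Approximating path covers}\label{sec:core}

Fix numbers $m_\tau$ with $m\le\min(2n,W)$ and constants $\beta,\gamma>0$. From now on, constants in $O(\cdot)$ may also depend on $\beta$ and $\gamma$. Let $U^*$ be an unknown path cover of length at most $2W$. We look for a path cover with nearly the same length and profile. Scale the instance so that $W=n$. Since $n$ serves only as an upper bound on the number of clients, we may assume that it is large. Each of a bounded number of steps below loses at most $\beta n$.

\subsection{A sparse graph}

Move the clients and terminals to a lattice $\lambda\Z^d$, where $\lambda$ is a small constant. Clients keep the labels of their original boxes. Build a spanner by Fact~\ref{f:span}. Subdivide its edges of length at least $1/2$ into pieces of length between $1/8$ and $1/4$, move the new vertices to the lattice, and merge duplicates. We get a graph $G$ with $O(n)$ edges, all of length in $[\lambda,1/2)$, and with $O(1)$ vertices and edges in each unit cube. If $\lambda$ and the stretch of the spanner are chosen well enough, then at a loss of $\beta n$ we may assume that $U^*$ consists of walks in $G$, and we may ignore the displacement of the clients.

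Orient the edges arbitrarily. Let $2^J$ be the least power of two exceeding one plus the Euclidean diameter of the vertex set. Then $J=O(L)$ and $m2^J=O(n)$.

\subsection{Cells and connectivity}

A \emph{random dissection} consists of the half-open dyadic cubes of side $2^j$, for the \emph{levels} $0\le j\le J$, all translated by one uniformly random vector in $\{0,\dots,2^J-1\}^d$. Take such a dissection, and call its cubes that contain a vertex \emph{cells}. There are $O(nL)$ cells, and $O(1)$ of them have level $J$. Let $E(Q)$ be the set of edges with tail in $Q$. An edge \emph{crosses} $Q$ if exactly one of its ends is in $Q$.

The next lemma is Arora's patching argument \cite{Ar}, applied to a spanner as in Rao and Smith \cite{RS}. We use it only to control connectivity. For a set $F$ of segments between vertices, call a component of $(V(G),F)$ a \emph{boundary component} of $Q$ if it has vertices both inside and outside $Q$, or contains an end of an edge crossing $Q$.

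\begin{lemma}\label{l:patch}
For any constant $\beta'>0$, we can find in time $nL^{O(1)}$ a set $F$ of $O(n)$ segments, of expected total length at most $\beta'n$, such that every cell has $O(1)$ boundary components.
\end{lemma}

\begin{proof}
For each hyperplane on which one coordinate is a fixed integer, let $X$ be the set of ends of the edges crossing it. Declare them alive, and process the $(d-1)$-dimensional dyadic faces in the hyperplane by increasing level. If $g>g_0$ live vertices project to a face of level $j$, join them by a tree and keep only one of them alive. By the usual strip construction, the tree has length $O(2^jg^{1-1/d})=O(2^j(g-1)g_0^{-1/d})$. Put the tree into $F$ if the hyperplane belongs to the grid of level $j$. This has probability $2^{-j}$ and is independent of the process, which depends only on the other coordinates of the shift. So the hyperplane contributes $O(g_0^{-1/d}|X|)$ in expectation. The sizes $|X|$ add up to $O(n)$, and we take $g_0$ large.

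Each tree in $F$ lies in two adjacent cubes of its level, separated by its hyperplane. Hence, if it has vertices both inside and outside $Q$, its hyperplane contains a face of $Q$. So every boundary component contains a vertex within distance $1$ of $Q$ that belongs to the set $X$ of one of the $2d$ hyperplanes bounding $Q$. These vertices project to $O(1)$ faces of the level of $Q$, and those of one face lie in at most $g_0$ components.
\end{proof}

Put $\pi_c=m_c(\delta_{b_c}-\delta_{a_c})$. A \emph{plan} consists of a permitted coloring of the clients and, for each color $c$, a set $H_c$ of edges of $G$ with an integer flow $y^c$ on it. We require that $H_c\cup F$ connects every client of color $c$ to $a_c$, and that $|y^c_e|\le M'$ for a constant $M'$ fixed later. An edge $e\in H_c$ \emph{costs} $\ell_e|y^c_e|$ if $y_e^c\ne0$, and $2\ell_e$ otherwise. The cost of the plan is the cost of all its edges plus $\sum_c\|\pi_c-\partial y^c\|$.

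\begin{lemma}\label{l:plan}
A plan of cost $C$ can be turned, in time $nL^{O(1)}$, into a path cover with the same profile and length at most $(1+\beta')C+2|F|\cdot(\text{number of colors})$, for any constant $\beta'>0$.
\end{lemma}

\begin{proof}
For a color $c$, take the arcs of $y^c$ with their multiplicities, and both directions of the other edges of $H_c$ and of $F$. The integer measure $\pi_c-\partial y^c$ has total variation $O(n)$. Add arcs that transport it, using Fact~\ref{f:match}. After adding $m_c$ arcs from $b_c$ to $a_c$, the digraph is balanced. Remove these $m_c$ arcs from an Euler tour of the component of $a_c$.
\end{proof}

\subsection{Heavy and light cubes}

Let $\mu$ be the measure with mass $\ell_e$ at the tail of each edge $e$. Let $\nu$ be defined in the same way, with $\ell_e$ multiplied by the number of traversals of $e$ in $U^*$. Both have total mass $O(n)$.

Take a second, independent random dissection; we reserve the word \emph{cube} for its members. Two independent grids are a device from harmonic analysis for non-doubling measures \cite{NTV}. Fix a large constant $M$. A cube $q$ is \emph{heavy} if it is maximal with $\nu(q)>M\mu(q)$. It is \emph{light} if $\mu(q)>0$ and it is not contained in a heavy cube. A cell is \emph{active} if it has level $J$ or its parent is not contained in a heavy cube.

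Fix a color, and let $x$ be its net flow in $U^*$, so that $\partial x=\pi_c$. Let $Z$ be the vector measure with mass $x_e(\mathrm{head}(e)-\mathrm{tail}(e))$ at the tail of each edge $e$. Its variation is dominated by $\nu$. For a light cube $q$ put $g_q=Z(q)/\mu(q)$. For $0\le l\le J$ define
\[
Y_l=\sum_{q\text{ light of level }l}g_q\,\mu|_q,\qquad
Z^{\ge l}=\sum_{q\text{ heavy of level}\ \ge l}Z|_q,\qquad Z_l=Y_l+Z^{\ge l}.
\]
Put $Z_{-1}=Z$ and $D_l=Z_{l-1}-Z_l$. Then $D_l$ has integral zero on every cube of level $l$. The following lemma is a form of the Calder\'on--Zygmund decomposition.

\begin{lemma}\label{l:mart}
$\sum_{l=0}^J|D_l|=O(n\sqrt L)$ and $\sum_{l=1}^J|Y_{l-1}-Y_l|=O(n\sqrt L)$.
\end{lemma}

\begin{proof}
Let $\omega=\mu+\nu$ and $u(q)=(Z(q),\mu(q))/\omega(q)\in\R^{d+1}$. This is a bounded martingale with respect to $\omega$. By the orthogonality of its increments, $\sum\omega(q')|u(q')-u(q)|^2=O(n)$, where the sum is over all cubes $q$ and their children $q'$. Since $\sum\omega(q')=O(nL)$, the Cauchy--Schwarz inequality gives $\sum\omega(q')|u(q')-u(q)|=O(n\sqrt L)$.

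On light cubes the last coordinate of $u$ is at least $1/(M+1)$. So $|g_{q'}-g_q|=O(|u(q')-u(q)|)$ when $q$ and $q'$ are light, which bounds the contribution of the light children to both sums. The remaining contributions come from heavy cubes and from light cubes of level $0$. These are pairwise disjoint, and each such cube $q$ contributes at most $\nu(q)+M\mu(q)$.
\end{proof}

\subsection{Short descriptions of boundaries}

Let $x_Q$ be the restriction of $x$ to $E(Q)$. The next lemma is the heart of the algorithm.

\begin{lemma}\label{l:key}
For any constant $\beta'>0$ there are families $\mathcal S_Q\ni0$ of measures of total mass zero, one family for each cell $Q$, such that
\[
\E\sum_{Q\text{ active}}\ \min_{\sigma\in\mathcal S_Q}\|\partial x_Q-\sigma\|\le\beta'n .
\]
Each family has $2^{O(L^{(d-1)/2})}$ members, each supported on $L^{O(1)}$ points. The families do not depend on $U^*$, and all of them can be computed in time $n2^{O(L^{(d-1)/2})}$.
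\end{lemma}

\begin{proof}
Let $\kappa=\lceil\frac12\log_2L\rceil+\kappa_0$ for a large constant $\kappa_0$, and let $S=\kappa+\lceil\log_2L\rceil$. The constants in the error bounds below do not depend on $\kappa_0$, provided that $n$ is large enough.

The measure $\partial x_Q$ equals $\pi_c|_Q$ plus masses $\pm x_e$ at the heads of the edges crossing $Q$. An edge crosses the grid of level $j$ with probability $O(2^{-j})$, and $m=O(2^{-J}n)$. Therefore
\begin{equation}\label{e:var}
\E\sum_{Q\text{ of level }j}|\partial x_Q|=O(2^{-j}n).
\end{equation}

\emph{Step 1: expansion into dipoles.} Fix a piecewise polynomial $C^2$ function $\theta\ge0$, supported in $[-1,1]^d$, whose integer translates sum to $1$. Let $Q$ have level $j$. For $s\ge0$ and $v\in2^{j-s}\Z^d$, put $\theta_{s,v}(p)=\theta(2^{s-j}(p-v))$. For $s=-1$ use the single function $1$, with $v$ the center of $Q$. Let $\Pi_s\sigma=\sum_v(\int\theta_{s,v}\,d\sigma)\,\delta_v$. For $\sigma=\partial x_Q$ we have $\Pi_{-1}\sigma=0$, and
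\[
\Pi_s\sigma-\Pi_{s-1}\sigma=\sum_f\alpha_f\xi_f,
\]
where $f$ ranges over the functions $2^{j-s}\theta_{s,v}\theta_{s-1,w}$, $\xi_f=2^{s-j}(\delta_v-\delta_w)$, and $\alpha_f=\int f\,d\sigma$. We say that $f$ has \emph{depth} $s$. Its support has diameter $O(2^{j-s})$, and $|\nabla f|=O(1)$, $|\nabla^2f|=O(2^{s-j})$. Each point lies in $O(1)$ supports of depth $s$. Since $\|\sigma-\Pi_S\sigma\|=O(2^{j-S})|\sigma|$, by \eqref{e:var} the truncation at depth $S$ causes an expected total error of $O(2^{-S}Ln)=O(2^{-\kappa}n)$.

Let $\mathcal F_s$ be the set of $f$ of depth $s$ whose support contains a terminal in $Q$ or the head of an edge crossing $Q$. All other $f$ have $\alpha_f=0$. For $f\in\mathcal F_s$ we have $\|\xi_f\|=O(1)$. Moreover $|\mathcal F_s|=O(2^{(d-1)s})$; for $s>j$ this holds because only $O(2^{(d-1)j})$ edges cross $Q$. Call $f\in\mathcal F_s$ \emph{regular} if $s\le j$ and its support contains the head of a crossing edge. Such a support lies within distance $O(2^{j-s})$ of the boundary of $Q$. Note that
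\begin{equation}\label{e:collar}
\Pr[\text{a fixed point is within }O(2^{j-s})\text{ of the cell grid of level }j]=O(2^{-s})\quad(s\le j),
\end{equation}
and that this remains true when the cubes are fixed.

\emph{Step 2: prediction.} Put $R_{j,0}=Y_j$ and $R_{j,t}=Y_{j-t}-Y_{j-t+1}$ for $1\le t\le j$. Then, for $s\le j$,
\begin{equation}\label{e:split}
Z=\sum_{t=0}^sR_{j,t}+\sum_{l=0}^{j-s}D_l+Z^{\ge j-s}.
\end{equation}
For a regular $f$ of depth $s$, let $\alpha'_f=\alpha_f-\sum_{t\le s}\int_Q\nabla f\cdot dR_{j,t}$. For any other $f$, let $\alpha'_f=\alpha_f$. We claim that, for each $s\le S$,
\begin{equation}\label{e:res}
\E\sum_{Q\text{ active}}\ \sum_{f\in\mathcal F_s}|\alpha'_f|=O(2^{-s}n\sqrt L).
\end{equation}

The $s$ levels $j<s$ contribute $O(s2^{-s}n)$, by \eqref{e:var} and $|f|=O(2^{j-s})$. The other irregular functions see only $\pi_c$, and contribute $\sum_jO(2^{j-s}m)=O(2^{-s}n)$. For a regular $f$, we replace
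\[
\alpha_f=\sum_{e\in E(Q)}x_e\bigl(f(\mathrm{head}(e))-f(\mathrm{tail}(e))\bigr)\qquad\text{by}\qquad\int_Q\nabla f\cdot dZ .
\]
By Taylor's formula and \eqref{e:collar}, the error is $\sum_{j\ge s}O(2^{s-j}2^{-s}n)=O(2^{-s}n)$. It remains to treat the last two terms of \eqref{e:split}.

Let $q$ be a cube of level $l\le j-s$. If $q\subseteq Q$, then $D_l(q)=0$ gives $|\int_q\nabla f\cdot dD_l|=O(2^{l-j+s})|D_l|(q)$. This is nonzero for $O(1)$ regular functions of depth $s$, and only on an event of probability $O(2^{-s})$. With probability $O(2^{l-j})$ the cube $q$ is cut by the cell grid of level $j$, and then it contributes $O(|D_l|(q))$. So $D_l$ contributes $O(2^{l-j})|D_l|$ at level $j$. Summing over $j\ge l+s$ and then over $l$ gives $O(2^{-s}n\sqrt L)$, by Lemma~\ref{l:mart}.

Finally, let $p$ be a point of a heavy cube of level $h$, and let $\rho$ be one plus its distance to the complement of this cube. It contributes through $Z^{\ge j-s}$ only if $j\le h+s$ and its cell of level $j$ is active. The latter requires $2^j=\Omega(\rho)$. So at most $s+O(1)+\log_2^+(2^h/\rho)$ levels $j$ matter. A union bound over the levels of the cubes gives $\Pr[2^h/\rho>2^t]=O(L2^{-t})$. Thus the expected number of such levels is $O(s+\log L)$. By \eqref{e:collar}, the total contribution is $O(2^{-s}(s+\log L)n)$. Since $S=O(\log L)$, this proves \eqref{e:res}.

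\emph{Step 3: small dictionaries.} We have $\Pi_S\partial x_Q=\sum_{t=0}^S\sigma_{Q,t}$, where
\[
\sigma_{Q,t}=\sum_{f\in\mathcal F_t}\alpha'_f\xi_f+\sum_{s=t}^S\ \sum_{f\in\mathcal F_s\text{ regular}}\Bigl(\int_Q\nabla f\cdot dR_{j,t}\Bigr)\xi_f .
\]
On each cube $q$ of level $j-t$, the measure $R_{j,t}$ is a constant vector times $\mu$. Only $O(2^{(d-1)t})$ such cubes meet the supports in the second sum. So this sum is a linear combination of the measures
\[
\xi_{q,i}=\sum_{s=t}^S\ \sum_{f\in\mathcal F_s\text{ regular}}\Bigl(\int_{Q\cap q}\partial_if\,d\mu\Bigr)\xi_f\qquad(1\le i\le d),
\]
whose coefficients are the coordinates of those constant vectors. These measures, and the $\xi_f$ with $f\in\mathcal F_t$, do not depend on $U^*$. Drop the zero ones and scale the rest to norm $1$. Then $\sigma_{Q,t}$ is a combination of $N_t=O(2^{(d-1)t})$ known unit vectors.

Let $A_{Q,t}$ be the sum of the absolute values of its coefficients. By \eqref{e:collar}, the measures $\xi_{q,i}$ contribute $\sum_{s\ge t}O(2^{-s})|R_{j,t}|$ to the expected sum of the $A_{Q,t}$ at level $j$. Together with \eqref{e:res}, Lemma~\ref{l:mart} and $|Y_j|=O(n)$, this gives
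\[
\E\sum_{Q\text{ active}}A_{Q,t}=O(2^{-t}n\sqrt L)\quad(t\ge1),\qquad\E\sum_{Q\text{ active}}A_{Q,0}=O(nL).
\]

\emph{Step 4: rounding.} Discard $\sigma_{Q,t}$ if $t>\kappa$ or $A_{Q,t}<n^{-2}$. Otherwise let $\hat A\in[A_{Q,t},2A_{Q,t})$ be a power of two. As $A_{Q,t}\le n^{O(1)}$, there are $O(L)$ choices for it. Round the coefficients towards zero to multiples of $\eta_t\hat A/N_t$, where $\eta_0=2^{-\kappa}/L$ and $\eta_t=4^{t-\kappa}$ for $t\ge1$. The error is at most $2\eta_tA_{Q,t}$. The result is described by an integer vector of length $N_t$ and $\ell_1$-norm at most $N_t/\eta_t$, and there are at most $(2e(1+1/\eta_t))^{N_t}$ such vectors.

Let $\mathcal S_Q$ consist of all sums that can arise in this way. Then
\[
\log|\mathcal S_Q|=O\Bigl(\kappa\log L+\sum_{t=1}^\kappa2^{(d-1)t}(\kappa-t+1)\Bigr)=O(L^{(d-1)/2}).
\]
The expected total error is
\[
O\Bigl(2^{-\kappa}n+\sum_{t=1}^\kappa4^{t-\kappa}2^{-t}n\sqrt L+\sum_{t>\kappa}2^{-t}n\sqrt L\Bigr)=O(2^{-\kappa_0}n),
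\]
which is at most $\beta'n$ for large $\kappa_0$. All these measures are supported on the ends of $O(2^{(d-1)S})=L^{O(1)}$ dipoles. The dictionaries of all cells of one level can be computed in time $nL^{O(1)}$.
\end{proof}

\subsection{The dynamic program}

A \emph{labeled plan} is a plan together with a measure $\sigma^c_Q$ for every cell $Q$ and color $c$, taken from the family $\mathcal S_Q$ of that color. Add a root above the cells of level $J$, labeled with $\pi_c$. Let $\hat\sigma^c_Q$ be the sum of the labels of the children of $Q$, or $\partial y^c_Q$ if $Q$ has level $0$. The \emph{value} of a labeled plan is the cost of its edges plus $\sum_{c,Q}\|\sigma^c_Q-\hat\sigma^c_Q\|$, the root included. For each color these differences add up to $\pi_c-\partial y^c$. Hence the cost of a plan is at most its value.

\begin{lemma}\label{l:exists}
For suitable $M$ and $M'$, there is always a labeled plan with the profile of $U^*$, and its expected value is at most $|U^*|+2\beta n$.
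\end{lemma}

\begin{proof}
Keep the coloring of $U^*$, and let $H_c$ be the set of edges used by color $c$. Let $y^c$ be zero on the edges whose tails lie in heavy cubes, and equal to the net flow $x^c$ elsewhere. A unit cube that is not inside a heavy cube has $\nu\le M\mu=O(M)$, so $|y^c_e|\le M'$ for a constant $M'$. Label each active cell with its best approximation from Lemma~\ref{l:key}, and each other cell with $0$.

An edge outside the heavy cubes costs no more than its traversals in $U^*$. The edges inside them cost at most $2\nu(\R^d)/M$ per color. If $Q$ is a maximal cell contained in a heavy cube, then $\hat\sigma^c_Q=0$, and $\|\sigma^c_Q\|$ is at most $\sum_{e\in E(Q)}\ell_e|x^c_e|$ plus the error at $Q$. The cells below it contribute nothing. Any other cell, and the root, contributes at most the errors at itself and at its children. So the value is at most $|U^*|+O(n/M)$ plus twice the total error. Choose first $M$, and then $\beta'$ in Lemma~\ref{l:key}.
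\end{proof}

\begin{theorem}\label{thm:cover}
For fixed $\beta,\gamma>0$, one can compute in time $n2^{O(L^{(d-1)/2})}$ a random list of $L^{O(1)}$ path covers with the following property. For every path cover $U^*$ of length at most $2W$, the list contains a path cover whose profile is within a factor $1+\gamma$ of that of $U^*$ in every coordinate, and the shortest such member has expected length at most $|U^*|+\beta W$.
\end{theorem}

\begin{proof}
We optimize over labeled plans from the bottom up. For each color $c$, the state of a cell $Q$ records the label $\sigma^c_Q$ and the partition of the boundary components induced by $H_c\cap E(Q)$. It also records which blocks are connected to a client of color $c$ in $Q$, and which block is connected to $a_c$. We reject a partial plan if some client is connected neither to $a_c$ nor to a boundary component. By Lemmas~\ref{l:patch} and~\ref{l:key} there are $2^{O(L^{(d-1)/2})}$ states. Combining the states of the children takes one transportation problem of size $L^{O(1)}$ per color.

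A cell of level $0$ has $O(1)$ choices for its edges. The clients at a vertex are colored one at a time and merged along a balanced binary tree. The whole computation tree then has depth $O(L)$.

We index each table by the state and by the profile, whose nonzero coordinates are rounded down to powers of $1+\gamma'$. For each index we store one partial plan of least value, together with its exact profile. Fix any labeled plan. By induction, the table at a node of height $h$ has an entry with the same state, no larger value, and a profile within a factor $(1+\gamma')^h$. For a suitable $\gamma'=\Theta(\gamma/L)$ this factor is at most $1+\gamma$, and there are $L^{O(1)}$ rounded profiles.

Convert all entries of the root by Lemma~\ref{l:plan}. The theorem follows from Lemmas~\ref{l:patch} and~\ref{l:exists}, after dividing $\beta$ by a constant.
\end{proof}

\section{The approximation scheme for all values of $k$}\label{sec:scheme}

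For a bounded instance, try all $L^{O(1)}$ vectors $(m_\tau)$ of the form in Lemma~\ref{l:types} with $m\le\min(2n,W)$. Apply Theorem~\ref{thm:cover} with the $\gamma$ of Lemma~\ref{l:repair} and with $\beta$ so small that $\beta W\le\eps\,\opt$. Apply Lemma~\ref{l:repair} to every listed path cover that satisfies its hypothesis, and return the best result. For the correct vector we have $m\le\opt$, so the expected length is $(1+O_d(\eps))\opt$. The time is $n2^{O(\log^{(d-1)/2}n)}$.

The reduction of \cite{ACL} replaces $n$ by $k$ in the exponent. In a bounded instance, move every client to the nearest point of $(\eps/k)\Z^d$. By Fact~\ref{f:hk} this changes lengths by $O_d(\eps)\opt$, and it leaves $T=O(k^d)$ locations. By \cite[Sections 3.3 and 3.4]{ACL}, some optimal solution has at most $T$ tours that serve more than one location. So full tours serving a single location can be split off until at most $T^2k$ clients remain. That argument uses only the triangle inequality. Running our algorithm on the remaining clients of each ring gives the main theorem.

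\begin{theorem}\label{thm:main}
For fixed $d\ge2$ and $\eps>0$, and for all $k\le n$, a $k$-tour cover of $n$ points in $\R^d$ of expected length at most $(1+\eps)\opt$ can be found in time
\[
O(n\log n)+n\cdot2^{O((\log2k)^{(d-1)/2})}.
\]
In particular, $k$-TC has an approximation scheme with running time $n^{1+o(1)}$ on the plane, and a PTAS in $\R^3$.
\end{theorem}

There are at most $n+1$ partitions into rings and $n^{O_d(1)}$ pairs of dissections. Trying all of them makes the algorithm deterministic, at the price of a factor $n^{O_d(1)}$.

\section{No PTAS in doubling metrics}\label{sec:hard}

A metric has \emph{doubling dimension} at most $D$ if every ball is covered by $2^D$ balls of half its radius. The notation of this section is independent of the previous ones, and the constants in $O(\cdot)$ are absolute unless we say otherwise. We reduce from the following problem.

\begin{fact}[\cite{BK}]\label{f:cut}
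For a cubic graph, let $u^*$ be the least fraction of edges left uncut by a bipartition of its vertices. There are constants $u,g>0$ with $u+g\le1$ such that it is NP-hard to distinguish $u^*\le u$ from $u^*\ge u+g$.
\end{fact}

Our instance forces many \emph{red} and \emph{blue} vehicles to travel between two points. The red ones are needed at full capacity for a distant location, so only the blue ones can afford to serve large groups of clients on the way. We build one element whose cost is quadratic in the blue flow, and another which prefers a blue flow that is either empty or full. From these we make an electrical network whose energy measures $u^*$. We then substitute this network repeatedly into its own edges, in the manner of the Laakso graphs \cite{La}. The energies of the levels add up, while the length does not grow.

\subsection{Elements and charges}

An \emph{element} of length $\ell$ is a graph with edge lengths and two terminals at distance $\ell$. Some of its other vertices are \emph{light sites}, and some are \emph{heavy sites}, which have weights. A \emph{routing} consists of a red and a blue multiset of arcs. Each must conserve flow outside the terminals, and together they must touch every light site. Let $r$ and $b$ be their net values from the first terminal to the second. The \emph{charge} of a routing is its length plus the weight of the heavy sites that no blue arc touches. Each element has a constant \emph{offset}, and we define
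\[
\text{\emph{excess}}=\text{charge}-\ell(r+b/2)-\text{offset}.
\]

A \emph{corridor} of length $\ell$ and even capacity $\kappa\ge2$ is a grid graph with $\kappa$ rows, $Q+1$ columns and spacing $\ell/Q$. Its terminals are the ends of the bottom row. The vertices of the inner columns are heavy sites of weight $\ell/Q$. Every site touched by blue has an outgoing blue arc, so the charge is at least $\ell(|r|+\max(\kappa,|b|))-\kappa\ell/Q$.

Conversely, let $b$ be even. Send one blue walk from terminal to terminal along each row, in suitable directions, and send all remaining flow along the bottom row. The charge is at most $\ell(|r|+\max(\kappa,|b|))+2\kappa^2\ell/Q$. The blue arcs are connected and touch all sites and both terminals. We ignore these two error terms until Section~\ref{sec:inst}, where $Q$ is chosen.

A \emph{crossing} of even capacity $M$ and length $1$ has terminals $s,t$ and is built as follows; other lengths are obtained by scaling. Take an $M\times M$ grid of light sites with spacing $\xi=1/(20M)$. Join $s$ to the whole left column, and $t$ to the whole right column, by edges of length $\frac12-\frac1{160}+\frac\xi2$. Join a new vertex $s'$ to the bottom row, and a new vertex $t'$ to the top row, by edges of length $\frac14-\frac1{160}+\frac\xi2$. Add corridors of length $1$ and capacity $M$ from $s$ to $s'$ and from $t'$ to $t$, and an edge $st$ of length $1$. The offset is $(2+\frac1{20}-\frac1{80})M$.

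\begin{lemma}\label{l:grid}
Consider $X\le M$ left--right paths and $Y\le M$ bottom--top paths in an $M\times M$ grid. If $\mathrm{load}(v)$ of them contain the vertex $v$, then $\sum_v\max(\mathrm{load}(v)-1,0)\ge XY/1600$.
\end{lemma}

\begin{proof}
For a vertex $v$ of load at least $2$, let $i(v)\le M/16$ be the largest integer $i\ge0$ such that at least $32i$ paths meet the $\ell_\infty$-ball $B(v,i)$. Select disjoint balls $B(v,2i(v))$ greedily, by decreasing radius. The corresponding balls $B(v,4i(v))$ cover all vertices of load at least $2$.

Let $v$ be a selected center and $i=i(v)$. At most $(32(4i+1))^2$ pairs of paths meet in $B(v,4i)$. If $i=0$, then $v$ contributes at least $1$ to the sum. Otherwise at least $32i$ paths meet each of the spheres of radii $i+1,\dots,2i$, and each sphere has at most $16i$ vertices. So $B(v,2i)$ contributes at least $16i^2$. In both cases the number of pairs is at most $1600$ times the contribution. By planarity, all $XY$ pairs of paths of different kinds meet.
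\end{proof}

\begin{lemma}\label{l:cross}
There is an absolute constant $c_1\in(0,\frac12]$ such that every routing of a crossing of length $1$ has excess at least $c_1\dist(b,\{0,M\})$. For $r=M$ and $b\in\{0,M\}$ there is a routing of excess $0$ in which blue touches all heavy sites.
\end{lemma}

\begin{proof}
For $b=0$, send the red flow along the rows. For $b=M$, send the blue flow along the columns and the red flow along $st$. In both cases route the corridors as above. The excess is $0$.

For the lower bound, treat each corridor as an edge that carries its net flows. It is charged at least $M$, plus $1$ for each red unit. Decompose each color into cycles and $|r|$, respectively $|b|$, simple paths between the terminals. Every visit to a grid vertex pays $\xi$, namely $\xi/2$ from each of its two arcs. Assign the rest of the length of each path to that path. Subtract $1$ from a forward red path and $\frac12$ from a forward blue path, and add these amounts to backward paths.

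A forward red path that enters on the left, stays in the grid and leaves on the right is left with $-\frac1{80}$. So is a forward blue path that runs in this way from the bottom to the top. Let there be $xM$ and $yM$ such paths. Every other red path is left with at least $0$, and each of the $Y'$ other blue paths with at least $\frac15$. Let $\chi M^2$ be the sum of Lemma~\ref{l:grid} for the $(x+y)M$ paths. Since every grid vertex is visited, the excess is at least
\[
\tfrac M{20}\bigl(\chi+\tfrac14(1-x-y)\bigr)+\tfrac15Y'.
\]
Each of these paths has at least $M$ grid vertices, so $\chi\ge x+y-1$. By Lemma~\ref{l:grid}, also $\chi\ge\min(x,1)\min(y,1)/1600$.

If $x+y\le1$, the bracket is at least $(1-x)(1-y)/1600\ge y(1-y)/1600$. If $x+y>1$, averaging the two bounds on $\chi$ shows that the bracket is at least $\frac14(x+y-1)+\min(x,1)\min(y,1)/3200$. This is at least $y(1-y)/3200$ for $y\le1$, and at least $(y-1)/4$ for $y>1$. Finally, $|b-yM|\le Y'$.
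\end{proof}

\subsection{The skeleton}

Let the cubic graph have $N$ vertices, and fix an integer $D$. Let $\gamma\le g/2$ and $c_0\le c_1/2$ be absolute constants whose reciprocals are integers. Let $T=\Theta(N^{1/D})$ be a multiple of $2/\gamma$ with $(T/2)^D\ge3N/2$, and put $a=c_0/T$. We assume that $N$ is large. Give the vertices $i$ distinct labels $\alpha_i\in\{0,\dots,T/2\}^D$, and give the edges $e$ distinct labels $\beta_e$ from the same set.

The skeleton lies in $\Z^{2D+5}$. The coordinates are two blocks of size $D$, a copy bit, three index bits, and time. For each of the two copies $A,B$ and each incident pair $(i,e)$, we define a \emph{wire}. It advances by one unit of time per step, and changes each coordinate by at most $1$.
\begin{enumerate}
\item It stays at $0$ for one step. In $T/2$ more steps it moves the first block to $\alpha_i$, through the points $\min(\alpha_i,t)$.
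\item \emph{First stage}, $T$ steps. It sets its copy bit in the first step and then stays in place, arriving at a vertex $p_i$ of its copy.
\item It stays in place for one \emph{switch step}, arriving at $p_i'$.
\item \emph{Second stage}, $T$ steps. It moves the second block to $\beta_e$ in $T/2$ steps, and then the first block to $0$, arriving at a vertex $q_e$ of its copy. At the inner vertices of this stage, the index bits hold a number from $1$ to $6$. This number specifies the rank of $e$ among the edges at $i$, and the rank of $i$ among the ends of $e$.
\item \emph{Third stage}, $\gamma T$ steps. It stays in place, and clears its copy bit in the last step.
\item It returns to $0$ in $T/2$ steps, by the reverse of the motion in item 1, and stays there for one step.
\end{enumerate}
All wires take $T'=(3+\gamma)T+3$ steps and join the same two terminals. They are disjoint inside the second stage. Edges used by several wires are merged, and we call the resulting edges \emph{wire edges}. The \emph{share} $\varphi_f$ of a wire edge $f$ is the number of wires that use it, divided by $6N$. As an exception, the shares of the switch steps are multiplied by $1-4a$.

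Put $M=2a/N$. For each $i$ add two \emph{switch edges} of share $M$, one from $p_i^A$ to $p_i'^B$ and one from $p_i^B$ to $p_i'^A$. The shares now form a flow of value $1$, and the shares of the wire edges add up to $T'-4a$. Finally, join every two vertices by a \emph{plain edge} whose length is their $\ell_\infty$-distance.

We define elements $\mathcal E_j(\Phi,\ell)$ of length $\ell$. The element $\mathcal E_0(\Phi,\ell)$ is a series of $\Phi$ corridors of length $\ell/\Phi$, with capacities $2,4,\dots,2\Phi$. Its offset is $3\Phi\ell/4$. To get $\mathcal E_j(\Phi,\ell)$, scale the skeleton by $\ell'=\ell/T'$, and make the following replacements.
\begin{itemize}
\item Each wire edge $f$ becomes $\mathcal E_{j-1}(\varphi_f\Phi,\ell')$.
\item Each edge $p_i^Ap_i'^B$ becomes a crossing of capacity $M\Phi$.
\item Each edge $p_i^Bp_i'^A$ becomes a corridor of capacity $M\Phi/2$, with offset $M\Phi\ell'/4$.
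\end{itemize}
The offset of $\mathcal E_j$ is the sum of the offsets of its parts. By flow conservation, its excess is the sum of the excesses of its parts, where a plain edge is credited with its advance in time in place of $\ell$.

Our network is $\mathcal E_h(\Phi^*,1)$, where $h=\lfloor\tau/a^2\rfloor$ for a small constant $\tau$, and $\Phi^*=2T(6N/a)^h$. At depth $h-j$, each $\Phi$ is a positive multiple of $2T(6N/a)^j$. So all capacities are even integers.

\subsection{The energies of the levels add up}

Put
\[
e_-=\frac{T}{4T'}\bigl(2+\gamma(1-\gamma)u^*\bigr),\qquad e_+=\frac{T}{4T'}(2+\gamma u^*).
\]

\begin{lemma}\label{l:energy}
For every small $\eta>0$ there is $\tau>0$, depending only on $\eta$, such that the following holds for large $T$. Every routing of the network has excess at least $\tau(e_--\eta)\Phi^*$. Some routing with $r=b=\Phi^*$ has excess at most $\tau(e_++\eta)\Phi^*$; in it the red arcs form $r$ paths, and the blue arcs are connected and touch all heavy sites.
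\end{lemma}

\begin{proof}
For a routing of $\mathcal E_j(\Phi,\ell)$, write $b=(1+w)\Phi$, and let $V$ be its excess divided by $\Phi\ell$. We measure flows in units of $\Phi$ and lengths in units of $\ell'$. The blue flow on a wire edge $f$ is written $\varphi_f(1+w_f)$. Let $\zeta=c_1/2$ and $A_j=1+Kja^2$, where $K$ is a large constant and $K\tau$ is small. Note that $a/T'=O(a^2)$.

The average of $\max(\kappa,|1+w|)$ over $\kappa\in[0,2]$, minus $(1+w)/2+3/4$, is a convex function of $w$. It equals $w^2/4$ on $[-3,1]$ and is nowhere larger than $w^2/4$. So $\mathcal E_0$ satisfies $V\ge pw-p^2$ for $|p|\le\frac12$, and it has a routing with $V\le w^2/4+1/T$ whenever $r\ge0$ and $b$ is even.

\emph{Lower bound.} We prove by induction that every routing of $\mathcal E_j$ satisfies
\begin{equation}\label{e:low}
V\ge pw-A_jp^2+B_j\quad\text{for all }|p|\le\zeta,\qquad\text{where }B_j=ja^2(e_--\eta/2).
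\end{equation}
Let $y_i$ and $y'_i$ be the blue flows in the crossing and the corridor at $i$, and put
\[
\Gamma=\sum_i\bigl(\dist(y_i,\{0,M\})+|y_i'-M/2|\bigr)+\sum_{\text{plain edges}}\text{length}\cdot|\text{blue flow}|.
\]
By Lemma~\ref{l:cross} and the bound for corridors, the switch edges and plain edges have total excess at least $c_1\Gamma$.

Let $s_i=1$ if $y_i\ge M/2$, and $s_i=-1$ otherwise. For $e=\{i,i'\}$ let $\bar s_e=(s_i+s_{i'})/2$. The mean of $\bar s_e^{\,2}$ is the fraction $u'\ge u^*$ of uncut edges. Define a potential $\psi$ on the skeleton. In copy $A$ it equals $aTs_i$ at $p_i$ and $p_i'$, and $\gamma aT\bar s_e$ at $q_e$. In copy $B$ it has the opposite values. It vanishes on the parts 1 and 6 of the wires and is linear along the stages. Let $\psi_f$ be its increment along $f$, so $|\psi_f|\le2a$ on wire edges. With all sums taken over the wire edges, we have
\begin{align*}
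&\sum\varphi_f\psi_f=0, &&\sum\varphi_f\psi_f^2=a^2T\bigl(2-\gamma(1-\gamma)u'\bigr),\\
&\Bigl|\sum\varphi_fw_f-wT'\Bigr|\le4a+\Gamma, &&\sum\varphi_fw_f\psi_f\ge2a^2T-2aT\,\Gamma .
\end{align*}
The first two follow by summing along each wire, using $s_i\bar s_e=\bar s_e^{\,2}$. The third holds because the blue flows on all edges, weighted by their advances in time, add up to $(1+w)T'$. For the fourth, the blue flows weighted by the increments of $\psi$ add up to zero. The switch edges contribute $-2aT\sum_is_i(y_i-y_i')$ to this sum. This is $-aTNM=-2a^2T$ if all $y_i\in\{0,M\}$ and $y_i'=M/2$. The deviations from these values, and the plain edges, change the sum by at most $2aT\,\Gamma$, since $|\psi|\le aT$ and plain edges have length at least $1$.

Apply \eqref{e:low} for $j-1$ to each wire edge, with $p+\lambda\psi_f$ in place of $p$. Here $\lambda=\frac12$ if $|p|\le\zeta/2$, and $\lambda=0$ otherwise. The terms with $\Gamma$ have a nonnegative sum, since $\zeta+aT\le c_1$. We obtain
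\[
V\ge pw-A_{j-1}p^2+B_{j-1}-O(a^2)(|p|+\tau)+\frac{a^2T}{T'}\Bigl(2\lambda-A_{j-1}\lambda^2\bigl(2-\gamma(1-\gamma)u'\bigr)\Bigr).
\]
Replacing $A_{j-1}$ by $A_j$ in the second term leaves a surplus of $Ka^2p^2$. If $\lambda=\frac12$, the last term is at least $a^2(e_--K\tau)$, and $Kp^2-O(|p|)\ge-O(1/K)$. If $\lambda=0$, the surplus alone exceeds $a^2$ plus the error term when $K$ is large. So \eqref{e:low} follows if we choose first $K$ large and then $\tau$ small. Now take $j=h$ and $p=0$.

\emph{Upper bound.} We show that for $r=\Phi$, and for any multiple $b$ of $2T(6N/a)^j$, some routing of $\mathcal E_j$ has
\[
V\le A_jw^2/4+1/T+ja^2(e_++\eta/2).
\]
Route red according to the shares. Let $(s_i)$ be an optimal bipartition, and put $y_i=(1+s_i)M/2$ and $y_i'=M/2$. The switch edges then have excess $0$, and no plain edge is used. In copy $A$, let $w_f$ equal $w+as_i$, $w-as_i$ and $w-a\bar s_e$ in the three stages. In copy $B$ use the opposite deviations from $w$. On the parts 1 and 6 let $w_f=w$. Flow conservation then determines the switch steps, where $w_f=(w+O(a))/(1-4a)$. All these flows have the divisibility required for $j-1$.

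In the three stages, the terms linear in $w$ cancel between the two copies. Hence
\[
\frac1{T'}\sum\varphi_fw_f^2\le w^2+4e_+a^2+O(a^2)(|w|+w^2+1/T).
\]
Insert this into the inductive bound, and use $O(|w|)\le Kw^2/8+O(1/K)$. The claim follows for large $K$, small $K\tau$ and large $T$. Finally, take $j=h$ and $w=0$. The blue arcs are connected because each corridor is spanned by connected blue arcs, the corridors form a connected graph, and all other blue arcs lie on paths between corridors.
\end{proof}

\subsection{The doubling dimension}

\begin{lemma}\label{l:doubling}
The shortest-path metric on the vertices of the network has doubling dimension bounded in terms of $D$.
\end{lemma}

\begin{proof}
Here constants may depend on $D$. Call the crossings, and the corridors outside crossings, \emph{atoms}. Every atom and every $\mathcal E_j$ of length $\ell$ has diameter $O(\ell)$. It is an isometric subspace of the network, because no outside path between its terminals is shorter than their difference in time. Atoms have bounded doubling dimension: a corridor is a subset of the $\ell_1$-plane, and a crossing is a union of three grids, each distorted by at most a constant factor.

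Consider a ball of radius $R$, and let $\delta$ be a small constant. Starting from the top, replace each $\mathcal E_j$ by its parts as long as these are longer than $\delta R$. Unless nothing is replaced, we get a graph $\mathcal G$ whose edges are plain edges and elements, all longer than $\delta R$. A terminal of any $\mathcal E_j$ is incident with just one part other than plain edges, and skeletons lie in a lattice. So each vertex of $\mathcal G$ is incident with $O(1)$ elements of each depth. Lengths at least halve with each depth, so the vertex lies in $O(1)$ skeletons whose unit is in $(\delta R,R]$. It is therefore incident with $O(1)$ plain edges of $\mathcal G$ of length at most $R$. A path of length $R$ traverses at most $1/\delta$ edges of $\mathcal G$. Hence the ball meets $O(1)$ elements of $\mathcal G$.

Each of these is an atom, or lies within distance $O(\delta R)$ of its own skeleton, which is a subset of $\ell_\infty^{2D+5}$ or of a line. In both cases its intersection with the ball is covered by $O(1)$ balls of radius $R/2$.
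\end{proof}

\subsection{The instance of $k$-TC}\label{sec:inst}

The numbers $\kappa\ell$ of all corridors add up to $O(\Phi^*)$. Indeed, those in the elements $\mathcal E_0$ add up to at most $2\Phi^*$, and each of the $h$ levels of switches adds $O(a^2\Phi^*)$. So the total heavy weight and the offset $C$ of the network are $O(\Phi^*)$. With $Q=(\Phi^*)^2$, the error terms that we ignored add up to $O(1)$.

Let $O$ and $t$ be the terminals of the network, and let $m=\Phi^*/2$. Attach a new vertex $z$ to $t$ by an edge of large constant length $\Lambda$. Let $k$ be an integer that is at least the number of light sites, and at least $\Lambda/\xi$ for every heavy weight $\xi$. Place
\begin{itemize}
\item one client at each light site,
\item $\lceil\xi k/\Lambda\rceil$ clients at each heavy site of weight $\xi$,
\item $mk$ clients at $t$, and $(m-1)k$ clients at $z$.
\end{itemize}
Coinciding clients can be spread along tiny segments, if distinct points are desired. Put $C_0=(2\Lambda+3)m+C=O(\Lambda\Phi^*)$.

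\begin{lemma}\label{l:inst}
$C_0+\tau(e_--\eta)\Phi^*-O(\Lambda)\le\opt\le C_0+\tau(e_++\eta)\Phi^*+O(\Phi^*/\Lambda+1)$.
\end{lemma}

\begin{proof}
View the tours of a solution as walks in the graph. Call a tour red if it serves a client at $z$, and blue otherwise. Let there be $m_R$ red tours, and $m_B$ blue tours that reach $t$. Remove the excursions to $z$, and orient both halves of each tour that reaches $t$ towards $t$. We get a routing with $r=2m_R$ and $b=2m_B$.

Let $H$ be the weight of the heavy sites that blue does not touch, and let the red tours serve $xk$ clients at $t$. Counting clients gives $m_R\ge m-1+H/\Lambda+x$ and $m_B\ge m-x$. The length of the solution is at least
\[
2\Lambda m_R+\text{charge}-H=(2\Lambda+2)m_R+m_B-H+C+\text{excess}\ge C_0+\text{excess}-O(\Lambda).
\]
Lemma~\ref{l:energy} gives the lower bound.

Conversely, take the routing from Lemma~\ref{l:energy}. Pair its red paths into $m$ tours and extend them to $z$. They have room for all clients at $z$ and at the light sites that they touch. The blue arcs form a connected flow of value $2m$, so they split into $2m$ walks from $O$ to $t$, which we pair into $m$ tours. So far the length is $C_0$ plus the excess.

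The blue tours must serve $n'=O(k\Phi^*/\Lambda+k)$ clients at sites. Interrupt them by at most $n'/k$ returns to $O$, so that each resulting tour serves at most $k$ of these clients. At least $m$ of the resulting tours pass through $t$. Fill them up there, and serve the at most $n'$ remaining clients at $t$ by $\lceil n'/k\rceil$ new tours. The network has diameter $O(1)$, so all this costs $O(\Phi^*/\Lambda+1)$.
\end{proof}

\begin{theorem}\label{thm:hard}
Assume ETH. There is an absolute constant $\eps_0>0$ with the following property. For every $c\ge1$ there is $D_c$ such that no algorithm with running time $2^{O(\log^cn)}$ approximates $k$-TC within a factor $1+\eps_0$ in metrics of doubling dimension $D_c$. In particular, $k$-TC has no PTAS in metrics of doubling dimension $D_1$.
\end{theorem}

\begin{proof}
The value of $e_-$ for $u^*\ge u+g$ exceeds the value of $e_+$ for $u^*\le u$ by at least $\frac1{16}\gamma(g-\gamma)\ge\gamma g/32$. Take $\eta=\gamma g/128$, the corresponding $\tau$, and then $\Lambda$ large. By Lemma~\ref{l:inst}, the optima in the two cases of Fact~\ref{f:cut} are separated by a factor larger than $1+\eps_0$, where $\eps_0>0$ does not depend on $D$. The doubling dimension is bounded by Lemma~\ref{l:doubling}, since adding $z$ and passing to a subspace keep it bounded.

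The instance has size, and can be built in time, $2^{O(h\log(NT))}=2^{O(N^{2/D}\log N)}$ for fixed $D$. So an algorithm as in the statement would solve the problem of Fact~\ref{f:cut} in time $2^{O(N^{3c/D})}$. That problem is NP-hard, so under ETH there is $\delta>0$ such that it cannot be solved in time $2^{O(N^\delta)}$. Take $D\ge3c/\delta$.
\end{proof}

The same proof excludes randomized algorithms under the randomized form of ETH.

\section{Final remarks}

We have shown that, for all capacities, $k$-TC can be approximated within $1+\eps$ in almost linear time on the plane and in polynomial time in $\R^3$. In doubling metrics, the quasi-polynomial running time of \cite{JS} is necessary under ETH, and the power of the logarithm in its exponent has to grow with the dimension.

The statement that one would most like to have is a PTAS in $\R^d$ for every fixed $d$. We have not proved it. For $d\ge4$ and unrestricted $k$, our running time is $2^{O(\log^{(d-1)/2}n)}$. By Theorem~\ref{thm:hard}, a PTAS would have to use more than the doubling property. Our lower bound does not appear to carry over to $\R^d$ either: its wires turn by a constant angle at each of the $h$ levels, and in Euclidean space this would multiply their length by $2^{\Omega(h)}$. We therefore expect a PTAS to exist, perhaps with cells that are elongated in the directions in which the vehicles travel. It would also be interesting to know whether time $O(n\log n)$ can be reached on the plane for all $k$.

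\end{document}
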